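\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{questions}[thm]{Questions}
\newcommand{\s}{\Sigma}
\newcommand{\T}{\mathcal T}
\newcommand{\Tb}{\overline{\mathcal T}}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\scal}{scal}

\title{Hyperbolic volume and the distance between handlebodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove (Theorem~\ref{thm:A}) that there is a constant $C_0$ so that every Heegaard surface $\s$ of a finite volume hyperbolic 3-manifold $M$ with $g(\s)>0.41\Vol(M)+C_0$ has Hempel distance at most 2. For closed $M$ and distance at least 3 we obtain a two-sided estimate (Theorem~\ref{thm:B}): the volume is comparable to the $L^1$ distance between the two handlebodies in Teichm\"uller space. The constants are independent of the genus, and there is no additive error.

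Both results rest on Theorem~\ref{thm:handle}, which bounds the cost of pinching the meridians of a handlebody with minimal boundary in terms of its volume.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, 3-manifolds are orientable. The letter $M$ denotes a connected complete hyperbolic 3-manifold of finite volume, with its cusps truncated when we speak of Heegaard surfaces. The letters $C$ and $c$ denote positive universal constants that may change from line to line; in particular, they never depend on the genus.

Let $M=V_1\cup_\s V_2$ be a Heegaard splitting. A \emph{meridian} of $V_i$ is an essential simple closed curve on $\s$ that bounds a disk in $V_i$. Hempel's \emph{distance} $d(\s)$ is the distance in the curve complex between the two sets of meridians \cite{Hempel}. S.~Schleimer \cite{Schleimer} showed that in a fixed closed manifold all Heegaard surfaces of large genus have distance at most 2. T.~Kobayashi and Y.~Rieck related the threshold to volume:

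\begin{thm}[Kobayashi, Rieck \cite{KR}]\label{thm:KR}
Given a Margulis constant $\mu$ and $r>0$, there is $\Lambda>0$ with the following property. If $M$ is a generic Dehn filling of the closed $r$-neighborhood of its $\mu$-thick part and $g(\s)>\Lambda\Vol(M)$, then $d(\s)\le2$.
\end{thm}

Here \emph{generic} is a condition on the slopes ensuring that the filling creates no new Heegaard surfaces. The constant is $\Lambda=76\lambda+29$, where $\lambda$ is the number of tetrahedra per unit volume in the J\o rgensen--Thurston triangulation.

We improve Theorem~\ref{thm:KR} in two ways. The first gives a small explicit coefficient. Let $v_8=3.6638\ldots$ be the volume of the regular ideal octahedron.

\begin{thm}\label{thm:A}
For every $\eta>0$ there is $g_\eta$ so that, for every $M$ and every Heegaard surface $\s\subset M$ of genus $g\ge g_\eta$,
\[
\Vol(M)\ \ge\ \Big(\frac{2v_8}{3}-\eta\Big)\,g\,\Big\lfloor\frac{d(\s)-1}{2}\Big\rfloor
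\qquad\text{whenever } d(\s)\ge3 .
\]
In particular, there is a universal constant $C_0$ so that the following holds:

If $g(\s)>0.41\Vol(M)+C_0$, then $d(\s)\le 2$.
\end{thm}

\begin{rmk}\label{rmk:linear}
Since $\Vol(M)>0.9$ \cite{GMM}, it follows that $g(\s)\le C\Vol(M)$ whenever $d(\s)\ge3$. So genericity is not needed in Theorem~\ref{thm:KR}, which answers a question of \cite{KR}.
\end{rmk}

The second improvement replaces the genus by a larger invariant of the splitting, for which the inequality can also be reversed. Let $\T$ be the Teichm\"uller space of $\s$. The \emph{$L^1$ norm} of a tangent vector at $X\in\T$ is the infimum of $\int_X|\mu|\,dA$ over the Beltrami differentials $\mu$ representing it, where $dA$ is hyperbolic area. Let $d_1$ be the resulting path metric. Its completion is the space $\Tb$ of marked noded surfaces (Lemma~\ref{lem:complete}).

\begin{dfn}
Let $V$ be a handlebody bounded by $\s$. Let $\DD(V)\subset\Tb$ be the set of surfaces on which some meridian is a node. Let $\HH(V)\subset\DD(V)$ be the set of surfaces whose nodes include the boundaries of disks cutting $V$ into balls and solid tori. For a splitting of a closed manifold, put
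\[
D(\s)=d_1\big(\HH(V_1),\HH(V_2)\big).
\]
\end{dfn}

\begin{thm}\label{thm:B}
There are universal constants $c,C>0$ so that if $M$ is closed and $d(\s)\ge3$, then
\[
c\,D(\s)\le\Vol(M)\le C\,D(\s),\qquad\text{and}\qquad D(\s)\ge\tfrac43v_8\,(g(\s)-1).
\]
\end{thm}

\begin{rmk}
The model for Theorem~\ref{thm:B} is a result announced by J.~Brock and J.~Souto (see \cite{Souto}), following \cite{Brock}. It compares the volume with a pants distance between the handlebodies of a strongly irreducible splitting, with constants that depend on the genus. The definition of $\HH(V)$ is adapted from theirs.
\end{rmk}

The proofs combine the existence of minimal Heegaard surfaces with the next two theorems. Most of our work goes into the first.

\begin{thm}\label{thm:handle}
Let $V$ be a handlebody of genus $g\ge2$ with a hyperbolic metric in which $\partial V$ is minimal, and let $X$ be the conformal structure of $\partial V$.
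\begin{enumerate}
\item For every $\eta>0$ we have $d_1(X,\DD(V))\le(2+\eta)\Vol(V)+\eta g+C_\eta$, where $C_\eta$ depends only on $\eta$.
\item $d_1(X,\HH(V))\le C(\Vol(V)+g)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:surface}
Let $M=V_1\cup_\s V_2$ be closed and let $g=g(\s)$.
\begin{enumerate}
\item $\Vol(M)\le\frac32D(\s)+Cg$.
\item Suppose that $n=\lfloor(d(\s)-1)/2\rfloor\ge1$. Then $d_1(\DD(V_1),\DD(V_2))$ is at least $\frac43v_8(g-1)$, and at least $n\big(\frac43v_8(g-1)-C\log g\big)$.
\end{enumerate}
\end{thm}

Our main tool is renormalized volume. Its use for upper bounds on volume is due to Schlenker \cite{Schlenker}, Kojima and McShane \cite{KM}, and Brock and Bromberg \cite{BB}. The idea of obtaining lower bounds by decreasing it, and restarting at noded surfaces, is due to Bridgeman, Brock and Bromberg \cite{BBB1,BBB2}, who work with incompressible boundary and the Weil--Petersson metric. We use Perelman's work in the manner of Agol, Storm and Thurston \cite{AST}, together with conformal gluing as in \cite{AB}. For renormalized volume in the presence of short meridians, see also \cite{VP}.

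\medskip\noindent{\bf Outline.}
Section~\ref{sec:main} deduces Theorems~\ref{thm:A} and~\ref{thm:B} from Theorems~\ref{thm:handle} and~\ref{thm:surface}. Section~\ref{sec:q} lists what remains open, and Section~\ref{sec:prelim} collects known facts. We study $d_1$ in Section~\ref{sec:L1} and prove Theorem~\ref{thm:surface} in Section~\ref{sec:vol}. In Section~\ref{sec:descent} we decrease renormalized volume until a meridian is short, and in Section~\ref{sec:cut} we cut along that meridian. Theorem~\ref{thm:handle} is proved in Section~\ref{sec:proof}.

\section{Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{sec:main}

Suppose that $M$ is closed and $d(\s)\ge3$, so that $\s$ is strongly irreducible. Ketover, Liokumovich and Song \cite{KLS} prove that such a surface is isotopic either to a minimal surface, or to the boundary of a neighborhood of a one-sided surface $F$ with a vertical tube attached.

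In the second case one handlebody is an $I$-bundle over $F^\circ=F\setminus\text{(open disk)}$, and the other has a meridian lying over $\partial F^\circ$. As $F$ has $g\ge2$ crosscaps, $F^\circ$ contains an essential arc and a disjoint one-sided curve. The arc gives a meridian of the $I$-bundle. The one-sided curve lifts to an essential curve on $\s$ missing both meridians, so $d(\s)\le2$. We may therefore assume that $\s$ is minimal.

Apply Theorem~\ref{thm:handle}(1) to both handlebodies. By Theorem~\ref{thm:surface}(2),
\[
n\big(\tfrac43v_8(g-1)-C\log g\big)\le(2+\eta)\Vol(M)+2\eta g+2C_\eta .
\]
Since $n\ge1$ and $\eta$ is arbitrary, this proves the inequality of Theorem~\ref{thm:A} for closed $M$.

For cusped $M$ we use a theorem of Zou \cite{Zou}, which is not needed elsewhere: if $d(\s)\ge3$, then the slopes on a boundary component whose filling lowers the distance lie in a bounded subset of its curve complex. So we can fill the cusps one at a time, keeping the manifold hyperbolic and the distance unchanged. Filling decreases volume, and the closed case applies. The last assertion of Theorem~\ref{thm:A} follows because $2v_8/3=2.442\ldots>1/0.41$.

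We turn to Theorem~\ref{thm:B}. The lower bound on $D(\s)$ is contained in Theorem~\ref{thm:surface}(2). With Theorem~\ref{thm:surface}(1) it gives $\Vol(M)\le CD(\s)$. Conversely, Theorem~\ref{thm:handle}(2) gives $D(\s)\le C(\Vol(M)+g)$, and $g\le C\Vol(M)$ by Remark~\ref{rmk:linear}. \qed

\section{Open Questions}\label{sec:q}

The coefficient in Theorem~\ref{thm:A} comes from three sharp constants: Nehari's $\frac12$, Kraus's $\frac32$ and Miyamoto's $v_8$. We have no reason to think that they are approached simultaneously, and we do not claim that $0.41$ is optimal. We have not computed $C_0$.

\begin{questions}
\begin{enumerate}
\item What is the lower limit of $\Vol(M)/g(\s)$ over splittings of distance at least 3, as the genus tends to infinity?
\item Does Theorem~\ref{thm:B} hold for cusped manifolds, if $T^2\times I$ is allowed as a piece in the definition of $\HH(V)$?
\item Does $D(\s)\le C(\Vol(M)+g(\s))$ hold for every Heegaard surface of a closed $M$? Our proof gives this whenever $\s$ is isotopic to a minimal surface.
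\end{enumerate}
\end{questions}

\section{Preliminaries}\label{sec:prelim}

\subsection*{Teichm\"uller space}
Let $S$ be a closed orientable surface and $P\subset S$ a finite set of \emph{marked points}, with $\chi(S\setminus P)<0$. Unless we say otherwise, $P=\emptyset$ and $S$ has genus $g\ge2$. For $X\in\T(S,P)$ let $\rho$ be the complete hyperbolic metric on $X\setminus P$. A \emph{curve} is an essential, nonperipheral simple closed curve, and $\ell_\beta$ is the length of the geodesic in the class of $\beta$.

Cotangent vectors are integrable holomorphic quadratic differentials $\phi$ on $X\setminus P$, paired with Beltrami differentials by $\re\int\phi\mu$. Write $\|\phi\|=|\phi|/\rho$ for the pointwise norm, and $\|\phi\|_2$, $\|\phi\|_\infty$ for its $L^2$ and supremum norms. The $L^1$ norm $\|\cdot\|_1$ is dual to $\|\cdot\|_\infty$. The mapping class group acts by isometries of $d_1$.

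The annulus $\{\zeta\in\mathbb C/\mathbb Z:0<\im\zeta<m\}$ has \emph{modulus} $m$, and we call $\im\zeta$ the \emph{height}. If it embeds conformally with core $\beta$, then $\ell_\beta\le\pi/m$. The standard collar of a short geodesic $\beta$ has modulus $\pi/\ell_\beta-O(1)$.

The augmented space $\Tb(S,P)$ is a union of strata, each a product of Teichm\"uller spaces; we give a stratum the sum of the $L^1$ norms. Let $Z\in\Tb(S,P)$ have set of nodes $\Gamma$. Choose a coordinate $s$ on its stratum, centered at $Z$, using Beltrami differentials supported away from the nodes. Let $|s|$ be the $L^1$ norm at $Z$. Opening each node by the relation $zw=e^{2\pi i\tau_\gamma}$ gives a surface $Z(s,\tau)$, which contains an annulus of modulus $\im\tau_\gamma$ around each $\gamma\in\Gamma$. We use the following standard facts \cite{Masur,Wolpert}.
\begin{itemize}
\item The family $Z(s,\tau)$ is holomorphic. The images of the sets $\{|s|<r,\ \im\tau_\gamma>1/r\}$ are the intersections with $\T(S,P)$ of a basis of neighborhoods of $Z$.
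\item As $Z(s,\tau)\to Z$, the hyperbolic metrics converge away from the nodes, and $\ell_\gamma\im\tau_\gamma\to\pi$.
\end{itemize}

\subsection*{Renormalized volume}
See \cite{KS,Schlenker,BBB1} for this material. Let $N$ be a convex cocompact hyperbolic 3-manifold with conformal boundary $X$. A conformal metric $\rho$ on $X$ determines a family of equidistant \emph{Epstein surfaces}, by a local construction on the sphere at infinity. For large $t$ they bound compact convex sets $N_t$, and
\[
W(\rho)=\Vol(N_t)-\tfrac14\tfrac{d}{dt}\Area(\partial N_t)+\pi t\chi(X)
\]
is independent of $t$. If $K$ is the curvature of $\rho$, the Polyakov formula states that
\begin{equation}\label{eq:polyakov}
W(e^{2u}\rho)-W(\rho)=-\tfrac14\int_X\big(|\nabla u|^2+2Ku\big)\,dA_\rho .
\end{equation}
If $N$ is a solid torus whose core has length $l$ and $\rho$ is flat, then $N_t$ is a round tube and $W(\rho)=-\pi l/2$.

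The \emph{renormalized volume} $V_R$ is the value of $W$ on the hyperbolic metric. Let $\phi$ be the Schwarzian derivative of the universal covering maps from $\mathbb H^2$ to the components of the domain of discontinuity. As $X$ varies,
\begin{equation}\label{eq:var}
dV_R(\mu)=\re\int_X\phi\mu .
\end{equation}
For hyperbolic $\rho$ the metric on the ends of $N$ is
\begin{equation}\label{eq:end}
dt^2+\rho(A_t\,\cdot\,,A_t\,\cdot\,),\qquad A_t=\cosh t+e^{-t}\Phi,
\end{equation}
where $\Phi$ is the traceless symmetric endomorphism, with eigenvalues $\pm\|\phi\|$, determined by $\re\phi$. Consequently
\begin{equation}\label{eq:volNt}
\Vol(N_t)=V_R+2\pi|\chi(X)|\int_0^t\cosh^2u\,du+\tfrac12e^{-2t}\|\phi\|_2^2 .
\end{equation}
These formulas hold for large $t$, and for all $t\ge1$ if $N$ is quasi-Fuchsian. Fuchsian manifolds have $V_R=0$.

The \emph{projective metric} $\rho_{\rm pr}$ is the pointwise infimum of the Poincar\'e metrics of round disks in the domain of discontinuity. The length of the bending lamination is $\Area(\rho_{\rm pr})-\Area(\rho)$, and $V_R$ is at least the volume of the convex core minus half this length \cite[Theorem 3.7]{BBB1}. Hence
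\begin{equation}\label{eq:proj}
V_R\ge-\tfrac12\big(\Area(\rho_{\rm pr})-\Area(\rho)\big).
\end{equation}

A univalent map on $\mathbb H^2$ has Schwarzian of norm at most $\frac32$ (Kraus). A locally univalent map whose Schwarzian has norm at most $\frac12$ is univalent (Nehari \cite{Nehari}).

Now fix a handlebody $V$ with boundary $S$. Each $X\in\T(S)$ is the conformal boundary of a unique convex cocompact structure on the interior of $V$. We write $V_R(X)$ for its renormalized volume, and $\sigma(X)$ for the infimum of the lengths of the meridians. The domain of discontinuity has systole $\sigma(X)$. So the covering map is not injective, but it is injective on disks of radius $\sigma(X)/2$. Therefore
\begin{equation}\label{eq:nehari}
\tfrac12<\|\phi\|_\infty\le\tfrac32\coth^2(\sigma(X)/4).
\end{equation}

\section{The $L^1$ metric}\label{sec:L1}

Marked points are allowed in the first three lemmas.

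\begin{lem}\label{lem:annulus}
Deform a surface by giving an annulus without marked points the modulus $\im\tau$ and the twist $\re\tau$. The $L^1$ speed of this deformation is at most $\pi^2|d\tau|/(2(\im\tau)^2)$. In particular, stretching an annulus from modulus $m$ to infinite modulus gives a path of length at most $\pi^2/(2m)$.
\end{lem}

\begin{proof}
Let $m=\im\tau$, and write $\phi=\sum c_ke^{2\pi ik\zeta}d\zeta^2$ on the annulus. The Beltrami differential of the deformation is the constant $i\,d\tau/(2m)$ there, so its pairing with $\phi$ is
\begin{equation}\label{eq:pair}
\re(ic_0\,d\tau)/2 .
\end{equation}
By the Schwarz lemma $\rho\le(\pi/m)^2|d\zeta|^2$ on the middle circle. Hence $|c_0|\le(\pi/m)^2\|\phi\|_\infty$.
\end{proof}

\begin{lem}\label{lem:length}
\begin{enumerate}
\item The functions $e^{-\ell_\beta/2}$ are $C$-Lipschitz for $d_1$.
\item There is a universal $\e>0$ so that $\|\sum b_\gamma\,d\ell_\gamma\|_\infty\ge\frac1\pi\max|b_\gamma|$ for real $b_\gamma$, whenever the sum is over distinct curves of length at most $2\e$.
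\end{enumerate}
\end{lem}

\begin{proof}
By Gardiner's formula \cite{Gardiner}, $d\ell_\beta$ is a sum over the lifts of $\beta$ to $\mathbb H^2$. A lift at distance $r$ from $z$ contributes a term of norm $\frac2\pi\cosh^{-2}r$ at $z$. The lifts have disjoint collars of width $ce^{-\ell_\beta/2}$. So each term is at most $Ce^{\ell_\beta/2}$ times the integral of $e^{-2\,{\rm dist}(z,\cdot)}$ over its collar. This function is integrable on $\mathbb H^2$, so $\|d\ell_\beta\|_\infty\le Ce^{\ell_\beta/2}$. This is (1).

For (2), take $z$ on a lift of the curve with largest $|b_\gamma|$. All other lifts of the curves in the sum have disjoint unit neighborhoods, and their distance from $z$ tends to infinity as $\e\to0$. By the same comparison, they contribute at most $\frac1\pi\max|b_\gamma|$ when $\e$ is small.
\end{proof}

We fix such an $\e$ for the rest of the paper, small enough also for the two statements about collars in Section~\ref{sec:cut}. Constants depending on $\e$ are universal.

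\begin{lem}\label{lem:complete}
The completion of $(\T(S,P),d_1)$ is $\Tb(S,P)$, and the inclusion of each stratum is $1$-Lipschitz. As $Z(s,\tau)\to Z$,
\begin{equation}\label{eq:near}
d_1(Z,Z(s,\tau))\le(1+o(1))|s|+\sum_{\gamma\in\Gamma}\frac{\pi^2}{2\im\tau_\gamma}.
\end{equation}
\end{lem}

\begin{proof}
Quadratic differentials of norm at most 1 on surfaces tending to $Z$ subconverge to one of norm at most 1 on $Z$. By duality, $d_1(Z(0,\tau),Z(s,\tau))\le(1+o(1))|s|$. By Lemma~\ref{lem:annulus} we can raise $\im\tau_\gamma$ arbitrarily at cost $\pi^2/(2\im\tau_\gamma)$, after which any given change in $\re\tau_\gamma$ costs arbitrarily little. So all sequences tending to $Z$ define a single point of the completion, and \eqref{eq:near} holds. The assertion about strata follows. Distinct noded surfaces have distinct length functions, so they give distinct points by Lemma~\ref{lem:length}(1).

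Conversely, let $X_k$ be a Cauchy sequence. Then $e^{-\ell_\beta(X_k)/2}$ converges uniformly in $\beta$. The curves whose lengths tend to 0 form a multicurve $\Gamma$, and all other lengths are bounded below. So $X_k$ has a pants decomposition containing $\Gamma$, and a dual curve to each pants curve not in $\Gamma$, with lengths bounded independently of $k$. By uniform convergence, the curves found for one large $k$ have bounded length for all later $k$. Thus the Fenchel--Nielsen coordinates other than the twists along $\Gamma$ are bounded, and $X_k$ subconverges in $\Tb(S,P)$.
\end{proof}

By Lemma~\ref{lem:annulus} and the collar lemma, a curve can be pinched at a cost bounded in terms of its length. A systole has length at most $C\log g$ and an embedded collar of width at least $c$, so it can be pinched at cost $C\log g$.

Given a handlebody $V$, Lemma~\ref{lem:length}(1) shows that $\sigma$ extends continuously to a map $\Tb\to[0,\infty]$. By \eqref{eq:var} and \eqref{eq:nehari}, $V_R$ extends to a locally Lipschitz function on $\{\sigma>0\}\subset\Tb$.

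\begin{lem}\label{lem:lengthen}
Every $X\in\T$ is joined to a point of $\T$ with $\sigma\ge\e$ by a path of length at most $C\sum_\gamma(\e-\ell_\gamma(X))_+$, where the sum is over meridians. Along the path, $\sigma\ge\min(\sigma(X),\e)$.
\end{lem}

\begin{proof}
Put $a_\gamma=(\e-\ell_\gamma(X))_+$ for meridians and $a_\gamma=0$ for other curves. By Lemma~\ref{lem:length}(2) and duality, at each point of $\T$ there is a vector $v$ with $\|v\|_1\le\pi\sum a_\gamma$ and $d\ell_\gamma(v)=a_\gamma$ for all curves shorter than $2\e$. A partition of unity gives a smooth vector field of norm at most $4\sum a_\gamma$ that satisfies these equations for all curves shorter than $3\e/2$. The systole is bounded below along the flow line from $X$. So by Mumford compactness the flow line has bounded Teichm\"uller speed, and it exists for time 1. This is the required path.
\end{proof}

\section{Comparing volumes and the proof of Theorem~\ref{thm:surface}}\label{sec:vol}

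An \emph{admissible metric} on a 3-manifold is a smooth metric $h$ on the manifold cut along a closed two-sided surface $F$, possibly empty, such that:
\begin{itemize}
\item every boundary component of the cut manifold is minimal;
\item the two sides of $F$ induce the same conformal structure on $F$.
\end{itemize}
Put $E(h)=\int(\scal_-/6)^{3/2}\,d{\rm vol}$, where $\scal_-$ is the negative part of the scalar curvature. For a hyperbolic metric, $E$ is the volume.

\begin{lem}\label{lem:perelman}
If $h$ is an admissible metric on $M$ that agrees with the hyperbolic metric outside a compact set, then $\Vol(M)\le E(h)$.
\end{lem}

\begin{proof}
Let $M$ be closed, and put $Q_h(\psi)=\int(8|\nabla\psi|^2+\scal\,\psi^2)$. Perelman's computation of the Yamabe invariant states that $\inf_\psi Q(\psi)/\|\psi\|_6^2\le-6\Vol(M)^{2/3}$ for every smooth metric on $M$; see \cite[Section 93]{KL} and \cite{AST}. On the cut manifold, H\"older's inequality gives
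\begin{equation}\label{eq:holder}
Q_h(\psi)\ge-6E(h)^{2/3}\|\psi\|_6^2\quad\text{for all }\psi .
\end{equation}

Choose $w>0$ on the cut manifold, with zero normal derivative, so that $h'=w^4h$ induces the same metric on both sides of $F$. Both sides are still minimal. Also $Q_{h'}(\psi)=Q_h(w\psi)$ and the $L^6$ norms correspond. So \eqref{eq:holder} holds for $h'$, with the same constant.

Since the mean curvatures match, Miao's smoothing \cite[Proposition 3.1]{Miao} gives smooth metrics $h_k\to h'$ in $C^0$. They agree with $h'$ outside shrinking neighborhoods of $F$ and have uniformly bounded scalar curvature. By H\"older's inequality again, $Q_{h_k}(\psi)\ge(1-o(1))Q_{h'}(\psi)-o(1)\|\psi\|_6^2$, uniformly in $\psi$. The closed case follows.

If $M$ has cusps, truncate them far out and fill along very long slopes. The Gromov--Thurston construction (see \cite{FKP}) extends $h$ over the solid tori with curvature near $-1$ and small volume. The hyperbolic volumes of the fillings tend to $\Vol(M)$, so the closed case applies.
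\end{proof}

\begin{pro}\label{pro:VR}
If $h$ is an admissible metric on a handlebody $V$ inducing $X$ on $\partial V$, then $V_R(X)\le E(h)$.
\end{pro}

\begin{proof}
Fix a large $T$. Give $S\times[0,T+1]$ the metric \eqref{eq:end} with $\Phi$ replaced by $b(t-T)\Phi$, where $b$ is a fixed smooth function that rises from 0 to 1 inside $(0,1)$. The boundary $S\times\{0\}$ is totally geodesic and conformal to $X$.

This metric is hyperbolic for $t\le T$. For $t\ge T$ it differs from $dt^2+\cosh^2t\,\rho$ by a relative error $O(e^{-2T})$ that is traceless to first order. So the Gauss curvature, the mean curvature and the squared norm of the second fundamental form of the level surfaces all change by $O(e^{-4T})$. Hence $\scal=-6+O(e^{-4T})$ on this shell, which has volume $O(e^{2T})$. By \eqref{eq:volNt}, the value of $E$ on $S\times[0,T+1]$ is
\[
\Vol(N_{T+1})-V_R(X)+O(e^{-2T}).
\]
The implied constants here depend on $X$.

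By Brooks's theorem \cite{Brooks} (see \cite{FPS} for this form), there are $X'$ arbitrarily close to $X$ for which the set $N'_{T+2}$ associated with $X'$ embeds isometrically in a finite volume hyperbolic manifold $M'$. Replace the metric on the handlebody $N'_{T+1}\subset M'$ by that of $(V,h)\cup S\times[0,T+1]$, perturbed near $t=T+1$ to match. For fixed $T$ the perturbation tends to zero smoothly as $X'\to X$. Lemma~\ref{lem:perelman} for $M'$ now gives $0\le E(h)-V_R(X)+O(e^{-2T})$. Let $T\to\infty$.
\end{proof}

\begin{lem}\label{lem:block}
For $X,Y\in\T$ there is an admissible metric on $S\times I$, inducing $X$ and $Y$ on the boundary, with $E\le\frac32d_1(X,Y)+Cg$.
\end{lem}

\begin{proof}
By \eqref{eq:var} and Kraus's bound, the quasi-Fuchsian manifold with boundary $X\sqcup Y$ has $V_R\le\frac32d_1(X,Y)$. By \eqref{eq:volNt}, $\Vol(N_1)\le V_R+Cg$. On each end, interpolate over $1\le t\le2$ from \eqref{eq:end} to $dt^2+\rho$. Kraus's bound and Cauchy's estimates control $\Phi$ and its derivatives, so these shells have bounded curvature and volume at most $Cg$.
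\end{proof}

\begin{lem}\label{lem:fill}
Let $\alpha$ and $\beta$ be curves that fill $S$. If they are nodes of $Z_\alpha$ and $Z_\beta$ respectively, then $d_1(Z_\alpha,Z_\beta)\ge\frac43v_8(g-1)$.
\end{lem}

\begin{proof}
Let $f$ be pseudo-Anosov with mapping torus $M_f$. Lemmas~\ref{lem:perelman} and~\ref{lem:block}, applied to $M_{f^j}$, give $j\Vol(M_f)\le\frac32j\,d_1(X,fX)+Cg$. Hence $\Vol(M_f)\le\frac32d_1(X,fX)$ for all $X\in\Tb$; compare \cite{KM,BB}.

Take $f=T_\alpha^kT_\beta^{-k}$ and $X=Z_\beta$. A Dehn twist along a node fixes the noded surface, so $\Vol(M_f)\le3d_1(Z_\alpha,Z_\beta)$. As $k\to\infty$, the manifolds $M_f$ are longer and longer Dehn fillings of the double of the pared manifold $(S\times I;\alpha\times0,\beta\times1)$. This pared manifold is acylindrical, so it has a hyperbolic structure with geodesic boundary. By Miyamoto \cite{Miyamoto}, such a structure has volume at least $\frac12v_8|\chi(\partial)|$, which here is $v_8(2g-2)$. Thus $4v_8(g-1)\le3d_1(Z_\alpha,Z_\beta)$.
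\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
(1) By Lemmas~\ref{lem:perelman} and~\ref{lem:block}, it suffices to approximate each $Z\in\HH(V)$ by the boundaries of admissible metrics on $V$ with $E\le Cg$. After opening superfluous nodes slightly, we may assume that the nodes are exactly the boundaries of disks cutting $V$ into balls and solid tori. There are at most $3g-3$ of them.

Give each ball the metric of a hemisphere of $S^3$. Give each solid torus the metric of a quotient of $S^2_+\times\mathbb R$ by a screw motion, where $S^2_+$ is a hemisphere. These metrics have totally geodesic boundary and $E=0$, and they realize every marked conformal structure on the boundary.

At each side of each node, use Fermi coordinates over isothermal coordinates to make the metric Euclidean on a half-ball of radius $2r$. A cutoff at scale $r$ does this with curvature bounded as $r\to0$, keeping the boundary totally geodesic and its conformal structure unchanged. Remove the half-balls of radius $r$, and join the two sides by half of a fixed rotationally symmetric neck, scaled by $r$. Since $E$ is scale invariant, each node contributes at most $C$. As $r\to0$ the boundary tends to $Z$.

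(2) Curves fill exactly when their distance in the curve complex is at least 3, so the first bound is Lemma~\ref{lem:fill}. For the second, divide a path from $\DD(V_1)$ to $\DD(V_2)$, with interior in $\T$, into $n$ parts of equal length. Pinch a systole at each interior division point. Together with the two meridians at the ends, this gives $n+1$ curves. Since $d(\s)>2n$, two consecutive ones fill. By Lemma~\ref{lem:fill}, each part has length at least $\frac43v_8(g-1)-C\log g$.
\end{proof}

\section{Decreasing the renormalized volume}\label{sec:descent}

Fix a handlebody $V$ of genus $g\ge2$.

\begin{lem}\label{lem:lower}
For each $R>0$ there is $C_R$ so that $\sigma(X)\ge R$ implies $V_R(X)\ge-C_Rg$. For each $\eta>0$ there is $R$ so that $\sigma(X)\ge R$ implies $V_R(X)\ge-\eta g$. These constants do not depend on $g$.
\end{lem}

\begin{proof}
Locally univalent maps on $\mathbb H^2$ with a given bound on $\|\phi\|_\infty$ and a given 2-jet at a point form a compact family. A closed round disk in the image of one of them lies in the images of all nearby ones. By \eqref{eq:nehari}, $\rho_{\rm pr}/\rho$ is therefore bounded in terms of $R$, and \eqref{eq:proj} gives the first assertion.

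Suppose now that $\sigma\ge1$, so that $\|\phi\|_\infty\le B$ for a universal $B$. A map whose Schwarzian vanishes on a ball is M\"obius. So by compactness, for each $\delta>0$ there is $\kappa>0$ with the following property: $\rho_{\rm pr}/\rho\le1+\delta$ at $z$ whenever the integral of $\|\phi\|^2$ over the unit ball about $z$ in $\mathbb H^2$ is at most $\kappa$. By Fubini's theorem, the other points of $X$ have area at most $C\|\phi\|_2^2/\kappa$. Thus \eqref{eq:proj} gives
\begin{equation}\label{eq:L2}
V_R\ge-C\delta g-C\|\phi\|_2^2/\kappa .
\end{equation}

Let $\sigma(X)\ge R=e^{2BT}$; we may assume $V_R(X)<0$. Flow from $X$ along $-\bar\phi/\rho$. While $\sigma\ge1$, the Teichm\"uller speed is at most $B$ and logarithms of lengths change at rate at most $2B$. So the flow exists, with $\sigma\ge1$, for time $T$. Along it $V_R$ decreases at rate $\|\phi\|_2^2$ and stays above $-Cg$. At some time, therefore, $\|\phi\|_2^2\le Cg/T$. By \eqref{eq:L2}, $V_R(X)\ge-C\delta g-Cg/(\kappa T)$. Choose $\delta$ small and then $T$ large.
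\end{proof}

By \eqref{eq:var} and \eqref{eq:nehari}, at every point of $\T$ we can decrease $V_R$ at rate more than $\frac12$. The next proposition shows that noded surfaces do not obstruct this.

\begin{pro}\label{pro:descent}
Let $0<\theta<\frac12$ and $\sigma(X)\ge R>0$. There is $Z\in\Tb$ with $\sigma(Z)=R$ and
\[
\theta\,d_1(X,Z)\le V_R(X)-V_R(Z).
\]
\end{pro}

\begin{proof}
On the complete space $\{\sigma\ge R\}\subset\Tb$, the function $V_R$ is continuous and bounded below. Ekeland's principle \cite{Ekeland} gives a point $Z$ of this space satisfying the stated inequality and
\begin{equation}\label{eq:ekeland}
V_R(Y)\ge V_R(Z)-\theta\,d_1(Y,Z)\quad\text{whenever }\sigma(Y)\ge R .
\end{equation}
Suppose that $\sigma(Z)>R$. Then \eqref{eq:ekeland} holds for all $Y$ near $Z$, the norms $\|\phi\|_\infty$ are bounded near $Z$, and no node of $Z$ is a meridian. We will find a smooth surface with $\|\phi\|_\infty<\frac12$, contradicting \eqref{eq:nehari}.

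\medskip\noindent{\bf Step One: opening the nodes.}
Fix $\theta'\in(\theta,\frac12)$ and put $\delta=(\theta'-\theta)/2$. Let $\Gamma$ be the set of nodes, possibly empty. For small $t>0$ let $Y_t(s,x)=Z(s,\tau)$, where $\tau_\gamma=im_\gamma$ and $m_\gamma=\pi^2/(2tx_\gamma)$. Minimize
\[
G_t(s,x)=V_R(Y_t(s,x))-V_R(Z)+\theta'|s|+t\sum_{\gamma\in\Gamma}(\theta'x_\gamma-\log x_\gamma)
\]
over $|s|\le r$ and $x\in[1/k,k]^\Gamma$, with $r$ small. For small $t$, \eqref{eq:near} and \eqref{eq:ekeland} give
\[
G_t(s,x)\ge\delta|s|+t\sum(\delta x_\gamma-\log x_\gamma).
\]
On the other hand $G_t(0,1,\dots,1)=O(t)$, because $V_R$ is Lipschitz near $Z$. So for a large fixed $k$ and all small $t$, the minimum is attained in the interior, with $|s|=O(t)$.

Let $Y_t$ be the minimizing surface and $\phi_t$ its Schwarzian. Let $c_\gamma$ be the constant Fourier coefficient of $\phi_t$ on the annulus around $\gamma$. By minimality, \eqref{eq:var} and \eqref{eq:pair},
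\begin{equation}\label{eq:crit}
|\partial_sV_R(v)|\le\theta'|v|\ \text{ for all }v,\qquad
\frac{m_\gamma^2}{\pi^2}\re c_\gamma=\frac1t\frac{\partial V_R}{\partial x_\gamma}>-\theta' .
\end{equation}
Let $t\to0$, passing to subsequences freely, so that $x\to x^\infty$. Away from the nodes $\phi_t$ converges to a bounded holomorphic differential on $Z$. By \eqref{eq:crit} and duality, its norm is at most $\theta'$.

\medskip\noindent{\bf Step Two: the limit along a short geodesic.}
Fix $\gamma\in\Gamma$, of length $\ell$ on $Y_t$, and lift it to the imaginary axis of the upper half-plane. The limit of the lifts of $\phi_t$ is invariant under all dilations, so it is $\kappa\,dz^2/z^2$ for some $\kappa\in\mathbb C$. Since $\ell m_\gamma\to\pi$, the coordinate $\pi\zeta/m_\gamma$ converges to $\log z$ up to real translation. Hence $c_\gamma m_\gamma^2/\pi^2\to\kappa$, and $\re\kappa\ge-\theta'$.

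Write $\kappa=(1-a^2)/2$. After normalization the covering maps converge to $z^a$, or to $\log z$ if $a=0$. So the complex length $L$ of $\gamma$ in the handlebody, taken near 0, satisfies $L/\ell\to\pm a$.

We claim that $a$ is real and nonzero. As $\gamma$ is not a meridian, it is loxodromic. Since $\|\phi\|_\infty$ is bounded, its complex length is small modulo $2\pi i$ throughout $U=\{|s|<r,\ \im\tau>1/r\}$. So $1/L$ is a holomorphic map from $U$ to the right half-plane. Put
\[
f(\lambda)=1/L\big(0,(i\pi^2\lambda/(2x^\infty_\beta))_{\beta\in\Gamma}\big),
\]
for $\re\lambda$ large. By the Julia--Carath\'eodory theorem, $f(\lambda)/\lambda$ tends to a real limit $b\in[0,\infty)$ as $\lambda\to+\infty$. The Kobayashi distance in $U$ between the parameters of $Y_t$ and those defining $f(1/t)$ tends to 0. By the Schwarz lemma, $t/L(Y_t)\to b$. Also $\ell/t\to2x_\gamma^\infty/\pi$. Hence $\pm2abx^\infty_\gamma=\pi$, which proves the claim.

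It follows that $\kappa$ is real and $-\theta'\le\kappa<\frac12$.

\medskip\noindent{\bf Step Three: the supremum.}
Let $z_t$ be a point where $\|\phi_t\|$ is largest. If $z_t$ stays away from the nodes, the limit of $\|\phi_t\|_\infty$ is at most $\theta'$. If $z_t$ stays at bounded distance from some $\gamma\in\Gamma$, the limit is at most $|\kappa|<\frac12$. Otherwise the lifts of $\phi_t$, based at $z_t$, converge to a bounded differential invariant under a one-parameter parabolic group. In a suitable upper half-plane coordinate this is a constant multiple of $dz^2$, and boundedness forces it to vanish. In all cases $\|\phi_t\|_\infty<\frac12$ for some $t$.
\end{proof}

\section{Cutting along a meridian}\label{sec:cut}

Let $Y\in\T$ satisfy $\e\le\sigma(Y)\le2\e$. Let $\rho$ be its hyperbolic metric, $N$ the corresponding structure on $V$, and $\gamma$ a shortest meridian. The collar of $\gamma$ lifts homeomorphically to the domain of discontinuity. As $\e$ is small, the lift contains an essential round annulus, which we normalize to be $\{e^{-10}<|z|<e^{10}\}$.

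The unit circle is disjoint from its translates, so it bounds a geodesic plane that embeds in $N$. Cut $N$ along this plane and attach two half-spaces. We obtain one or two convex cocompact handlebodies $V_j$, of genera $g_j\ge1$ with
\begin{equation}\label{eq:genus}
\sum(g_j-1)=g-2 .
\end{equation}
Their conformal boundary $Y'=\bigsqcup Y'_j$ is obtained by cutting $Y$ along the circle and attaching two round disks. Let $\Delta_1,\Delta_2\subset Y'$ be the larger disks $\{|z|\le e^5\}$ and $\{|z|\ge e^{-5}\}$ on the two sides of the cut. We write $\sum'$ for a sum over the components with $g_j\ge2$.

\begin{pro}\label{pro:cut}
For each component with $g_j\ge2$ there is $Y''_j\in\T(\partial V_j)$ with $\sigma(Y''_j)\ge\e$ and $d_1(Y'_j,Y''_j)\le C$, so that
\[
{\sum}'V_R(Y''_j)\le V_R(Y)+C .
\]
\end{pro}

\begin{proof}
{\bf Step One: annuli.}
Let $A\subset Y'$ be an essential annulus of modulus $m$. A horizontal circle of $A$ that meets $\Delta_i$ is essential, so it crosses the annulus of modulus $5/(2\pi)$ surrounding $\Delta_i$. By extremal length, the heights of such circles have measure at most $2\pi/5<2$. As $\Delta_i$ is connected, these heights form at most two intervals. So $A$ has a subannulus of modulus at least $(m-4)/5$ that misses both disks, and hence lies in $Y$.

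If the core of $A$ is a meridian of $V_j$, then the core of the subannulus is a meridian of $V$. Thus $m\le4+5\pi/\e$. It follows that $\sigma(Y_j')\ge c$ when $g_j\ge2$, and that the core geodesic of $V_j$ has length at most $C$ when $g_j=1$.

\medskip\noindent{\bf Step Two: a metric on $Y'$.}
On the round annulus write $\rho=e^{2w}|dz|^2/|z|^2$. The Schwarz lemma bounds $w$ above on $\{e^{-9}\le|z|\le e^9\}$, and the unit circle has length at least $\e$. Since $\Delta w=e^{2w}$ in the flat metric, Harnack's inequality and elliptic estimates bound $w$ and its derivatives on $\{e^{-5}\le|z|\le e^5\}$.

Inside this region, cut $w$ off to be zero near the unit circle. By \eqref{eq:polyakov} this changes $W$ by at most $C$. Now cut along the circle, and cap each side with a fixed rotationally symmetric metric. Call the resulting metric on $Y'$ $\hat\rho$, and its curvature $\hat K$.

The Epstein surfaces of $|dz|^2/|z|^2$ are tubes that meet the cutting plane orthogonally. So for large $t$, the capping cuts $N_t$ along a disk and attaches two standard solids of revolution. It therefore changes $W$ by a universal constant. Writing $F=W-\frac14\Area$, we obtain
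\begin{equation}\label{eq:cap}
\sum_jF(\hat\rho|_{Y_j'})\le F(\rho)+C .
\end{equation}
Outside $\Delta_1\cup\Delta_2$ we have $\hat\rho=\rho$, and near these disks $\hat\rho$ has bounded geometry.

\medskip\noindent{\bf Step Three: uniformizing.}
We claim that on each $Y_j'$,
\begin{equation}\label{eq:unif}
F(e^{2u}\hat\rho)\le F(\hat\rho)+C\quad\text{for all }u .
\end{equation}
We first construct one or two disjoint regions $\Omega$, together containing $\Delta_1\cup\Delta_2$, such that
\[
c\le\Area(\Omega)\le C,\qquad\int_\Omega\hat K\le0,\qquad\int_\Omega(u-\bar u)^2\le C\int_\Omega|\nabla u|^2,
\]
where $\bar u$ is the mean of $u$ on $\Omega$.

Cut $Y'$ along the geodesics of $Y$ shorter than $\e$, and let $\Omega_0$ be the component containing $\Delta_i$. None of these geodesics is a meridian, so $\Omega_0$ is not a disk; nor is it a sphere. By Gauss--Bonnet, $\int_{\Omega_0}\hat K\le0$.

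Cover $\Omega_0$, with bounded multiplicity, by small disks of a fixed radius and by the half-collars of its boundary curves. Do this so that the graph recording overlaps of area at least $c$ is connected. Each piece has area between $c$ and $C$ and satisfies a uniform Poincar\'e inequality. For a half-collar this holds because its circles have bounded length and its area element is comparable to a multiple of $e^r\,dr\,d\vartheta$.

Start with the pieces meeting $\Delta_i$, and add adjacent pieces one at a time. Stop when the area exceeds $\int_{Y'}|\hat K+1|$, or when $\Omega_0$ is exhausted. In either case the total curvature is nonpositive. Only boundedly many pieces are used, so the Poincar\'e inequality holds for their union. If the regions obtained from $\Delta_1$ and $\Delta_2$ meet, join them, adding boundedly many pieces. This gives the regions $\Omega$.

By \eqref{eq:polyakov},
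\[
4\big(F(\hat\rho)-F(e^{2u}\hat\rho)\big)=\int\big(|\nabla u|^2+2\hat Ku+e^{2u}-1\big)\,dA_{\hat\rho}.
\]
Outside the regions $\hat K=-1$, so the integrand is nonnegative. On a region $\Omega$, the Poincar\'e inequality gives $\int_\Omega(|\nabla u|^2+2\hat K(u-\bar u))\ge-C$. The expression $2\bar u\int_\Omega\hat K+\int_\Omega e^{2u}$ is nonnegative if $\bar u\le0$. If $\bar u>0$, it is at least $ce^{2\bar u}-C\bar u\ge-C$ by Jensen's inequality. This proves \eqref{eq:unif}.

If $g_j\ge2$, apply \eqref{eq:unif} to the hyperbolic metric, on which $F=V_R-\pi(g_j-1)$. If $g_j=1$, apply it to a flat metric of area 1, on which $F\ge-C$ by Step One. With \eqref{eq:genus} and \eqref{eq:cap} we get
\begin{equation}\label{eq:cutVR}
{\sum}'V_R(Y_j')\le V_R(Y)+C .
\end{equation}

\medskip\noindent{\bf Step Four: new short meridians.}
Let $g_j\ge2$, and write $\hat\rho=e^{2v}\rho'$ with $\rho'$ hyperbolic. With respect to $\rho'$,
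\[
\Delta v=e^{2v}-1-(\hat K+1)e^{2v}.
\]
Put $f=(e^{2v}-1)_+$. Integrating over $\{v>0\}$ gives $\int f\,dA_{\rho'}\le\int|\hat K+1|\,dA_{\hat\rho}\le C$. Moreover $f$ is subharmonic outside $\Delta_1\cup\Delta_2$.

Let $\beta$ be a meridian geodesic of $Y_j'$ shorter than $\e$, and let $U_\beta$ be its unit neighborhood. As $\e$ is small, the heights of points of $U_\beta$ differ by more than 2 from those of the ends of the collar of $\beta$. By Step One, a disk $\Delta_i$ that meets $U_\beta$ lies inside that collar. So $U_\beta$ misses both disks for all but at most two $\beta$. In that case $\beta$ is a meridian on $Y$, so its $\hat\rho$-length is at least $\e$. The mean value inequality in the universal cover gives
\[
\e-\ell_\beta(Y_j')\le\int_\beta(e^v-1)\,ds\le\int_\beta f\,ds\le C\int_{U_\beta}f\,dA_{\rho'} .
\]
The $U_\beta$ are disjoint, so $\sum_\beta(\e-\ell_\beta(Y_j'))_+\le C$. Lemma~\ref{lem:lengthen} now gives $Y_j''$, joined to $Y_j'$ by a path of bounded length on which $\sigma\ge c$. By \eqref{eq:var} and \eqref{eq:nehari}, $V_R$ changes by at most $C$ along this path. The proposition follows from \eqref{eq:cutVR}.
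\end{proof}

\section{Proof of Theorem~\ref{thm:handle}}\label{sec:proof}

\subsection*{Pinching one meridian}
By Proposition~\ref{pro:VR}, $V_R(X)\le\Vol(V)$. Let $\theta=1/(2+\eta)$. By Lemma~\ref{lem:lower} and continuity, there is $R$, depending only on $\eta$, so that $V_R\ge-\theta\eta g$ on $\{\sigma\ge R\}\subset\Tb$. If $\sigma(X)\ge R$, Proposition~\ref{pro:descent} gives $Z$ with $\sigma(Z)=R$ and
\[
d_1(X,Z)\le(2+\eta)\Vol(V)+\eta g .
\]
Otherwise take $Z=X$. Smooth surfaces near $Z$ have a meridian shorter than $2R$, which can be pinched at a cost depending only on $R$. This proves (1).

\subsection*{Marked points}
For (2) we cut repeatedly. Each cut leaves two marked points, which enlarge the hyperbolic metric and make later deformations more expensive. We control this by merging marked points whenever that is cheap.

For a finite set $P\subset S$, let $\NN\subset\Tb(S,P)$ be the set of surfaces with exactly one node, that node bounding a disk in $S$. The genus $g$ component of such a surface has fewer than $|P|$ marked points, counting the node. We write $\hat X$ for a point of $\T(S,P)$ lying over $X\in\T(S)$. By the Schwarz lemma, $\hat X\mapsto X$ is $1$-Lipschitz.

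\begin{lem}\label{lem:lift}
There is a universal $B$ so that if $d_1(\hat X,\NN)>B$, then every tangent vector $v$ at $X$ has a lift at $\hat X$ of norm at most $C\|v\|_1$.
\end{lem}

\begin{proof}
We first describe two situations in which $\hat X$ is at bounded distance from $\NN$.

(a) \emph{An embedded disk contains two marked points at Poincar\'e distance at most $b$.} Take a closest pair $p,q$ in the disk, at distance $r\le b$. The number of marked points within $2r$ of $p$ is bounded in terms of $b$. So some annulus centered at $p$, between radii $r$ and $2r$, has no marked points and has modulus bounded below in terms of $b$. Pinch it using Lemma~\ref{lem:annulus}.

(b) \emph{An embedded annulus contains two marked points whose heights are at least 1 from both ends.} Take two such points with consecutive heights. If the heights differ by more than 1, shrink the annulus between them to modulus 1, at cost at most $\pi^2/2$. Slit the annulus along a vertical line at distance at least $\frac14$ from both points. Now (a) applies with a universal $b$.

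Choose $B$ so that neither (b), nor (a) with $b=1$, occurs. Let $\phi$ be a holomorphic quadratic differential on the closed surface $X$, and let $z$ maximize $\|\phi\|$. By Cauchy's estimates, $\|\phi\|\ge\frac12\|\phi\|_\infty$ on a ball about $z$ of universal radius $r_0$. Fix universal constants $r_2\ll r_1\ll r_0$.

Suppose that every point of the ball is within $r_2$ of $P$. If the injectivity radius at $z$ is at least $r_1$, then (a) occurs with $b=1$. If it is less than $r_1$, then the ball lies deep in a collar and (b) occurs. So some point of the ball is at distance at least $r_2$ from $P$. At that point, by the Schwarz lemma, the hyperbolic metric of $X\setminus P$ is at most $C$ times that of $X$. Thus the supremum norm of $\phi$ on $X$ is at most $C$ times its supremum norm on $X\setminus P$. The lemma follows by duality.
\end{proof}

Let $\HH(V,P)\subset\Tb(S,P)$ consist of the surfaces some of whose nodes bound disjoint disks cutting $V$ into balls and solid tori. Put $h(\hat X)=d_1(\hat X,\HH(V,P))$. If $V$ is a solid torus, then $h=0$. For $g\ge2$ and a constant $A$, put
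\[
H_n(X)=\sup\{h(\hat X)-A|P|:\ |P|\le n,\ \hat X\text{ lies over }X\},\qquad H=\sup_nH_n .
\]

\begin{lem}\label{lem:H}
There are universal $A$ and $L$ so that $H_n(X)\le H_n(Y)+L\,d_1(X,Y)$ for all $n$, $X$ and $Y$.
\end{lem}

\begin{proof}
We show by induction on $|P|\le n$ that $h(\hat X)\le A|P|+H_n(Y)+L\,d_1(X,Y)$. Take a smooth path from $X$ to $Y$, of length $l$. By Lemma~\ref{lem:lift} and a partition of unity, we can lift it from $\hat X$ with its speed multiplied by at most a universal $L$, as long as the lift is more than $B$ from $\NN$. Stop if it comes within $B+1$ of $\NN$.

The lift cannot leave all compact sets before this happens. Indeed, it has finite length, so it converges in $\Tb(S,P)$. Its projection stays in a compact set, so any node of the limit bounds a disk in $S$. A noded limit would therefore lie in the closure of $\NN$.

If the lift reaches a point over $Y$, then $h(\hat X)\le Ll+A|P|+H_n(Y)$. This always happens when $|P|\le1$, as $\NN$ is then empty.

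Otherwise the lift stops over an initial segment of length $l_1$, within $B+2$ of some $Z\in\NN$. Let $\hat X'$ be the genus $g$ component of $Z$. By Lemma~\ref{lem:complete}, $d_1(Z,\HH(V,P))\le h(\hat X')$. Also $d_1(X',Y)\le B+2+l-l_1$. By induction,
\[
h(\hat X)\le Ll_1+(B+2)+A(|P|-1)+H_n(Y)+L(B+2+l-l_1).
\]
Take $A=(L+1)(B+2)$, and let $l\to d_1(X,Y)$.
\end{proof}

\begin{lem}\label{lem:Hcut}
With $Y$ and $Y_j'$ as in Section~\ref{sec:cut}, $H(Y)\le\sum'H(Y_j')+C$.
\end{lem}

\begin{proof}
Fix $n$. Let $Y^m$ be obtained from $Y$ by inserting a cylinder of modulus $m$ along the unit circle. By Lemma~\ref{lem:annulus}, $d_1(Y,Y^m)\le C$ for all $m$. So $H_n(Y)\le H_n(Y^m)+C$.

Take $m=5(n+1)$. For any choice of at most $n$ marked points on $Y^m$, the cylinder contains an open subcylinder of modulus 5 without marked points. Pinch it, at cost at most 1. The components of the resulting surface lie over the $Y_j'$ and have $|P|+2$ marked points in total. The product of their sets $\HH$ is contained in $\HH(V,P)$. By Lemma~\ref{lem:complete}, $H_n(Y^m)\le1+2A+\sum'H(Y_j')$.
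\end{proof}

\subsection*{Pinching a system of meridians}
We claim that there is a universal $K$ so that
\begin{equation}\label{eq:final}
H(X)\le4L\,V_R(X)+K(g-1)\quad\text{whenever }\sigma(X)\ge\e .
\end{equation}
We use induction on $g$. Apply Proposition~\ref{pro:descent} with $\theta=\frac14$ and $R=\e$. Approximate the resulting point by a smooth surface and apply Lemma~\ref{lem:lengthen}. This gives $Y\in\T$ with $\e\le\sigma(Y)\le2\e$ and
\[
d_1(X,Y)\le4\big(V_R(X)-V_R(Y)\big)+1 .
\]
Let $Y_j''$ be given by Proposition~\ref{pro:cut}. Lemmas~\ref{lem:H} and~\ref{lem:Hcut} give the first line below. The second uses the inductive hypothesis and \eqref{eq:genus}, and the third uses Proposition~\ref{pro:cut}:
\begin{align*}
H(X)&\le4L\big(V_R(X)-V_R(Y)\big)+{\sum}'H(Y_j'')+C\\
&\le4L\Big(V_R(X)-V_R(Y)+{\sum}'V_R(Y_j'')\Big)+K(g-2)+C\\
&\le4L\,V_R(X)+K(g-2)+C .
\end{align*}
When $g=2$ the sums are empty, so no inductive hypothesis is needed. The last constant $C$ does not depend on $K$, and taking $K$ equal to it proves \eqref{eq:final}.

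Finally, let $V$ and $X$ be as in Theorem~\ref{thm:handle}. At most $3g-3$ curves on $X$ are shorter than $\e$, so Lemma~\ref{lem:lengthen} gives $X'$ with $\sigma(X')\ge\e$ and $d_1(X,X')\le Cg$. Attach to $V$ the product given by Lemma~\ref{lem:block} for $X$ and $X'$. By Proposition~\ref{pro:VR}, $V_R(X')\le\Vol(V)+Cg$. Taking $P=\emptyset$ in the definition of $H$ and using \eqref{eq:final}, we get
\[
d_1(X,\HH(V))\le Cg+H(X')\le C(\Vol(V)+g).
\]
This proves (2) and completes the proof of Theorem~\ref{thm:handle}. \qed

\end{document}
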